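\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\ex}{\mathrm e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sa}{\mathsf a}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Dimerization and N\'eel order in high dimensions]{Columnar dimerization and N\'eel order in high-dimensional $SU(n)$-invariant quantum antiferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
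We consider spin-$S$ antiferromagnets on $\Z^d$ whose nearest-neighbor interaction is minus the projection onto the singlet. These models have $SU(n)$ symmetry, with $n=2S+1$. For large $d$ we prove that the ground state is N\'eel ordered when $n\le(8-\eps)d$. When $n\ge(8+\eps)d$ we prove that translation symmetry is spontaneously broken, with singlets arranged in columns. The main tool is an infrared bound for the bond energy.
\end{abstract}

\maketitle

\section{Introduction}

An antiferromagnet has two natural ways of lowering its energy. Its spins can point in opposite directions on the two sublattices, which breaks the rotation symmetry and gives N\'eel order. They can also bind into singlets that form a periodic pattern, which breaks the lattice symmetry and is known as dimerization, or valence bond solid order. The competition between the two has been a central theme of quantum magnetism since the large-$n$ theories of Affleck \cite{Aff}, Arovas and Auerbach \cite{AA}, and Read and Sachdev \cite{RS1,RS2}. Its standard model is the spin-$S$ Hamiltonian
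\begin{equation}\label{Ham}
H=-\sum_{\{x,y\}}P^{(0)}_{xy},
\end{equation}
where the sum runs over nearest neighbors and $P^{(0)}_{xy}$ projects onto the singlet. On a bipartite lattice this is the $SU(n)$ Heisenberg antiferromagnet with $n=2S+1$. Simulations find that N\'eel order gives way to dimerization between $n=4$ and $n=5$ on the square lattice \cite{HKT}, and between $n=9$ and $n=10$ on the cubic lattice \cite{BK}.

For chains, Nachtergaele and Ueltschi \cite{NU} proved dimerization when $S\ge8$, using the loop representation of Aizenman and Nachtergaele \cite{AN}. Aizenman, Duminil-Copin, and Warzel \cite{ADW} then treated all $S\geq1$, and $O(n)$-invariant perturbations were handled for large $n$ in \cite{BMNU}. In higher dimensions, N\'eel order is known for $S=\frac12$ \cite{DLS,KLS,CWNSK}, and for each $S$ once $d$ is large enough \cite{Uel,BKN}. The nearest-neighbor sum rule used in \cite{Uel} reaches $n$ of order $d^{1/3}$. In the opposite regime, Bj\"ornberg and Ryan \cite{BR} showed that spin correlations decay exponentially when $n$ exceeds a constant depending on $d$. Their result does not address the lattice symmetry. Nachtergaele and Ueltschi asked whether, in a fixed dimension $d>1$, dimerization occurs for large $S$.

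This question is of a different nature from the one for chains. A chain has two dimer coverings, and they serve as reference states for a Peierls argument. For $d>1$ there are exponentially many coverings, and all have the same energy at $n=\infty$. The degeneracy is lifted at order $1/n$ by flips of pairs of parallel dimers. This leads to a quantum dimer model \cite{RK,RS1} that has no potential term and no small parameter. Columnar order has been proved for quantum dimer models in which an attraction between parallel dimers dominates the flips \cite{GL}, but here any order has to be produced by the fluctuations themselves.

We answer the question for all large $d$. We also identify the pattern of singlets, and we show that the change from N\'eel order to dimerization takes place at $n\sim 8d$. This is the location predicted by Schwinger boson mean-field theory \cite{AA,RS2}.

The proof of dimerization has three parts. In Section \ref{sec energy} we show that for $n\ge(8+\eps)d$ the energy gained over a dimer covering comes from plaquette flips. In Section \ref{sec IR} we derive an infrared bound for $P^{(0)}_{xy}$. Gaussian domination \cite{FSS,DLS} concerns the operators that enter the interaction linearly, and we reach the bond energy by coupling auxiliary spins to the system. In Section \ref{sec columns} we combine the two. That an infrared bound can justify a mean-field calculation in high dimensions is an idea taken from Biskup and Chayes \cite{BC}. The results are stated in Section \ref{sec setting}, common tools are collected in Section \ref{sec prelim}, and N\'eel order is proved in Section \ref{sec Neel}.

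\section{Setting \& results}\label{sec setting}

Let $\Lambda=(\Z/L\Z)^d$ with $L\ge8$ even, and consider \eqref{Ham} on $\bigotimes_{x\in\Lambda}\mathbb C^n$, $n=2S+1\geq2$. The Hamiltonian is invariant under $SU(n)$, acting through the fundamental representation on even sites and its conjugate on odd sites. We write $\la\cdot\ra$ for the limit $\beta\to\infty$ of the Gibbs state at fixed $L$, and $E$ for the ground state energy. Let $e_L=-E/|\Lambda|$ and $e_\infty=\lim_{L}e_L$.

A state $\omega$ of the infinite system is a ground state if $\omega(O^*[H,O])\ge0$ for all local $O$. The lattice $\Z^d$ has $2d$ columnar dimer coverings,
\[
\mathcal C_i^{\pm}=\bigl\{\{x,x+\ee_i\}:(-1)^{x_i}=\pm1\bigr\},\qquad i=1,\dots,d .
\]
Our main result says that each of them is realized by a ground state.

\begin{theorem}\label{thm dimers}
For $\eps\in(0,\frac1{10})$ there exists $d_0$ such that the following holds for all $d\ge d_0$ and all $n\ge(8+\eps)d$. There are $2d$ ground states $\omega_i^\pm$ on $\Z^d$ with
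\[
\bigl|\omega_i^\pm(P^{(0)}_f)-\tfrac23\bigr|\le\eps\quad\text{if } f\in\mathcal C_i^\pm,
\qquad
\omega_i^\pm(P^{(0)}_f)\le\tfrac13+\eps\quad\text{for all other edges } f .
\]
The state $\omega_i^\pm$ is invariant under $SU(n)$ and under translations by $2\ee_i$ and by $\ee_j$, $j\ne i$. Moreover,
\[
\Bigl|\,e_\infty-\tfrac12-\bigl(\tfrac23\bigr)^{3/2}\tfrac{\sqrt d}{n}\Bigr|\le\eps\,\tfrac{\sqrt d}{n}.
\]
\end{theorem}

In particular, for each fixed $d\ge d_0$, dimerization occurs for all large $S$. The singlet probability on the columns stays near $\frac23$ even as $S\to\infty$. The reason is that parallel dimers keep rotating in pairs. If a fraction $a$ of them is unrotated, the flips gain an energy proportional to $a\sqrt{1-a}$, which is largest at $a=\frac23$. The proof of Theorem \ref{thm dimers} is completed at the end of Section \ref{sec columns}.

The second theorem shows that the constant $8$ marks the end of the N\'eel phase, to leading order in $d$. Define the order parameter
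\[
\mm_L=\frac{3n}{S(S+1)}\,\frac1{|\Lambda|}\sum_{x\in\Lambda}(-1)^{|x|}\la S_0^3S_x^3\ra .
\]
With this normalization, the $SU(n)$ average of a classical N\'eel state has order parameter $n/(n+1)$ in the infinite volume limit.

\begin{theorem}\label{thm Neel}
For $\eps\in(0,\frac1{10})$ there exist $d_0$ and $c,C>0$ such that, for all $d\ge d_0$:

(a) if $n\le(8-\eps)d$, then $\liminf_{L\to\infty}\mm_L\ge c$;

(b) if $n\ge(8+\eps)d$, then $\limsup_{L\to\infty}\mm_L\le C\,d^{1/4}n^{-1/2}$.
\end{theorem}

Part (b) is proved in Section \ref{sec columns} and part (a) in Section \ref{sec Neel}. From now on we use the notation
\[
z=2d,\qquad z'=z-2,\qquad u=\frac zn,\qquad\kappa=1+u,\qquad c_*=\max_{0\le a\le1}2a\sqrt{1-a}=\frac4{3\sqrt3}.
\]
Constants $c,C>0$ depend at most on $\eps$. The symbol $o(1)$ stands for a quantity that vanishes as $d\to\infty$, uniformly in $n$ and $L$.

\section{Singlet projections and reflection positivity}\label{sec prelim}

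\subsection{Basic relations}

Rotate the spins at odd sites by $\pi$ around the second axis, and label the basis by $1,\dots,n$. Then $P^{(0)}_{xy}$ becomes
\[
P_{xy}=|s\ra\la s|=\frac1n\sum_{a,b}E_x^{ab}E_y^{ab},\qquad s=\frac1{\sqrt n}\sum_a|a,a\ra,\quad E^{ab}=|a\ra\la b| .
\]
We use this definition for any pair of spins, and $T_{xy}$ denotes their transposition. For distinct $x,y,w$,
\begin{equation}\label{TL}
P_{xy}P_{xw}=\tfrac1nP_{xy}T_{yw},\qquad P_{xy}P_{xw}P_{xy}=\tfrac1{n^2}P_{xy}.
\end{equation}
Thus $\|P_{xy}P_{xw}\varphi\|=\frac1n\|P_{xw}\varphi\|$ and $\|[P_{xy},P_{xw}]\|\le\frac1n$. Expanding the square, we get for any set $N\not\ni x$ that
\begin{equation}\label{star}
\Bigl\|\sum_{y\in N}P_{xy}\varphi_y\Bigr\|^2\le\Bigl(1+\frac{|N|}n\Bigr)\sum_{y\in N}\|P_{xy}\varphi_y\|^2,
\qquad\text{so}\quad\sum_{y\in N}P_{xy}\le1+\frac{|N|}n .
\end{equation}
In particular $\Pi_x=\sum_{y\sim x}P_{xy}$ satisfies $0\le\Pi_x\le\kappa$. Note that $\la\Pi_x\ra=2e_L$.

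Let $\Psi$ be the projection onto the ground state space, normalized in the Hilbert--Schmidt norm. We view it as a vector on which operators act from the left. Then $H\Psi=E\Psi$ and $\la O\ra=\la\Psi,O\Psi\ra$. The matrix elements of $\Psi$ are nonnegative, because those of $\ex^{-\beta H}$ are. Hence every product of operators $P_{xy}$ has nonnegative expectation, and a sum of such expectations increases when terms are added. We refer to this as \emph{positivity}.

\subsection{Loops}

In the loop representation \cite{AN,Uel}, double bars are placed on the edges at times in $[0,\beta]$ with intensity $1/n$, and each loop has weight $n$. Let $K(x)$ be the probability that $0$ and $x$ lie on the same loop at time $0$, in the limit $\beta\to\infty$. Then $(-1)^{|x|}\la S_0^3S_x^3\ra=\frac13S(S+1)K(x)$ in the original basis. So $K$ is positive definite and $\mm_L=n|\Lambda|^{-1}\sum_xK(x)$.

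A loop passes all sites of one sublattice in the same time direction. The loops therefore induce a random permutation $\pi$ on any given set of such sites. Cutting the loops at these sites gives, for any permutation $\pi'$ of the corresponding spins,
\begin{equation}\label{perm}
\la\pi'\ra=\E\,n^{\#(\pi'\pi)-\#(\pi)} .
\end{equation}
Here $\#$ counts cycles, and $\beta\to\infty$ along a sequence for which the law of $\pi$ converges. In particular $\la T_{0x}\ra=\frac1n+(n-\frac1n)K(x)$ for even $x\ne0$.

\subsection{Reflection positivity}\label{sec RP}

We need the argument of \cite{DLS,FILS} in a form that allows auxiliary spins. Let $x\mapsto\bar x$ be a reflection in a pair of planes that cut edges and divide $\Lambda$ into $\Lambda_-$ and $\Lambda_+$. A \emph{half-system} $\mathsf X$ consists of:
\begin{itemize}
\item a finite-dimensional auxiliary space, with a real initial vector and a real final vector;
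\item a generator $\cG(t)$, and operators $B_x^{ab}(t)$ for the boundary sites $x$ of $\Lambda_-$. These are real matrices acting on the spins of $\Lambda_-$ and the auxiliary space, and they are piecewise constant in $t\in[0,\beta]$.
\end{itemize}
Given $\mathsf X$ and $\mathsf X'$, place $\mathsf X'$ on $\Lambda_+$ by reflection and form the generator
\[
\cG\otimes1+1\otimes\cG'+\frac1n\sum_{x,a,b}B_x^{ab}\otimes B_x'^{\,ab}.
\]
Let $Z(\mathsf X,\mathsf X')$ be its time-ordered exponential, traced over the spins and evaluated between the initial and final auxiliary vectors. Expand it in a Dyson series in the last term. Each coefficient is the product of a real number depending on $\mathsf X$ and the corresponding number for $\mathsf X'$. Hence
\begin{equation}\label{gram}
Z(\mathsf X,\mathsf X')=\la v_{\mathsf X},v_{\mathsf X'}\ra
\end{equation}
for vectors $v_{\mathsf X}$ in a real $L^2$ space. The same expansion, with a real matrix $O$ on $\Lambda_-$ inserted at time $0$, gives
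\begin{equation}\label{RP}
\la O\bar O\ra\ge\la O\ra^2,
\end{equation}
where $\bar O$ is the reflection of $O$.

\begin{lemma}\label{lem weights}
For any $r:\Lambda\to[0,\infty)$ we have $\sum_{\{x,y\}}r_xr_yP_{xy}\le e_L\sum_xr_x^2$.
\end{lemma}

\begin{proof}
Let $\Phi(r)$ be the largest eigenvalue of the left side minus the right side. Let $r^\pm$ be the reflection symmetric function that agrees with $r$ on $\Lambda_\pm$. Apply the Schwarz inequality to \eqref{gram} with $B_x^{ab}=r_xE_x^{ab}$ and let $\beta\to\infty$. This gives $\Phi(r)\le\frac12(\Phi(r^-)+\Phi(r^+))$.

Among the functions with values in a given finite set, choose a maximizer of $\Phi$ with the fewest edges on which $r_x\ne r_y$. If there is such an edge, reflect across it. Then $r^+$ and $r^-$ are both maximizers and one of them has fewer such edges, which is a contradiction. So the maximizer is constant, and $\Phi$ vanishes on constants.
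\end{proof}

\subsection{Trial states}

\begin{lemma}\label{lem trial}
(a) $2e_L\ge1+c_*\sqrt{z'}/n$.

(b) $2e_L\ge\bigl(m\sqrt u+\sqrt{(1-\frac1n)(1-m)}\,\bigr)^2$ for all $m\in[0,1]$.
\end{lemma}

\begin{proof}
Suppose that nonzero vectors $v_M$ with nonnegative entries satisfy the entrywise inequality $-Hv_M\ge\sum_{M'}X_{M'M}v_{M'}$, with $X$ symmetric and entrywise nonnegative. Summing against a Perron--Frobenius vector of $X$ shows that $-E\ge\|X\|$.

Our indices $M$ are the matchings of a $k$-regular graph $\mathsf G$, which is an even torus or a disjoint union of copies of one. Give $M$ a probability proportional to $h^{|M|}$, and choose $h$ so that each vertex is unmatched with probability $m\in(0,1)$. An edge is occupied with probability $p_1=(1-m)/k$, and both its ends are unmatched with probability $p_0=p_1/h$.

We have $p_0\ge m^2$. This is the inequality $Z_{\mathsf G-x}Z_{\mathsf G-y}\le Z_{\mathsf G}Z_{\mathsf G-x-y}$ of Heilmann and Lieb \cite{HL}. It follows by exchanging a matching of $\mathsf G-x$ and a matching of $\mathsf G-y$ along the alternating path from $x$, which cannot reach $y$ for reasons of parity. We test $X$ on the square root of the probability distribution. The operator that adds a given edge has expectation $\sqrt{p_0p_1}$ in this vector.

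(a) Let the vertices of $\mathsf G$ be the edges in $\mathcal C_1^+$, two of them being adjacent if they are opposite sides of a plaquette. Then $k=z'$. A matching $M$ defines a dimer covering, obtained by rotating the matched pairs. Let $v_M$ be the product of singlets on this covering. Each dimer contributes $v_M$ to $-Hv_M$. In a plaquette with two dimers, each of the two empty edges contributes $\frac1n$ times the flipped covering. So we can take $X=\frac12|\Lambda|+\frac2nX'$, where $X'$ adds or removes one edge of $M$. Since $\|X'\|\ge\frac12|\Lambda|\,m\sqrt{(1-m)z'}$, the choice $m=\frac23$ gives the claim.

(b) Let $\mathsf G=\Lambda$. Let $v_M$ have the vector $s'=(n-1)^{-1/2}\sum_{a\ge2}|a,a\ra$ on the edges of $M$, and $|1\ra$ on the other sites. We have $s=n^{-1/2}|1,1\ra+(1-\frac1n)^{1/2}s'$. Let $X$ describe the action of $P_f$ on edges $f$ that belong to $M$ or have both ends unmatched. Each edge then contributes $\bigl(\sqrt{p_0/n}+\sqrt{(1-\frac1n)p_1}\bigr)^2$ to the expectation of $X$.
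\end{proof}

\section{Energy estimates}\label{sec energy}

In this section $n\ge(8+\eps)d$, so that $u<\frac14$.

\subsection{Plaquette flips}

Let
\[
\cF_x=\sum_{(x,y,w,v)}P_{yw}P_{xy}P_{wv},
\]
where the sum is over oriented plaquettes starting at $x$. Each term is $\frac1n$ times the partial isometry that moves two singlets from $xy,wv$ to $xv,yw$.

For perpendicular unit vectors $t,y$, put
\[
Q_{ty}=P_{t,t+y},\qquad U_{ty}=nP_{y,y+t}P_{0y}P_{t,t+y},\qquad\ell_y=\sum_{t\perp y}Q_{ty}.
\]
Thus $\ell_y$ counts the singlets that are parallel and next to the edge $\{0,y\}$. We have $U_{ty}^*=U_{yt}$ and $U_{yt}U_{ty}=P_{0y}Q_{ty}$. On $\bigoplus_{y\sim0}\operatorname{ran}P_{0y}$, define the self-adjoint operators
\[
(A\varphi)_t=\sum_{y\perp t}U_{ty}\varphi_y,\qquad(D\varphi)_y=\ell_y\varphi_y .
\]
Then $\cF_0=\frac1nJ^*AJ$, where $J\varphi=(P_{0y}\varphi)_y$ and $\|J\|^2\le\kappa$.

\begin{lemma}\label{lem flips}
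We have $A^2=D+N_2$ and $A^3=AD+DA+N_3$, with $\|N_2\|,\|N_3\|\le Cz$. Each matrix entry of $A$ and of $N_2$ has norm at most $\kappa$. In particular $\|A\|\le C\sqrt z$ and $\|\cF_x\|\le C\sqrt z/n$.
\end{lemma}

\begin{proof}
Expand the powers of $A$ as sums over walks $y_0,y_1,\dots$ on the set of unit vectors. If the operator of each walk is unchanged when multiplied on the right by a projection $J_{\rm in}$ or on the left by a projection $J_{\rm out}$, its matrix elements are bounded by $\|J_{\rm out}\varphi'\|\,\|J_{\rm in}\varphi\|$. We then use the Schwarz inequality. By reversal of the walks it is enough to bound the sum of the $J_{\rm in}$.

In $A^2$ the walks with $y_2=y_0$ give $D$. For the others, $Q_{y_2y_1}$ commutes with $U_{y_1y_0}$, so we can take $J_{\rm in}=Q_{y_2y_1}$. The sum over $y_1$ is at most $\Pi_{y_2}\le\kappa$. This bounds the entries of $N_2$, and it follows that $\|N_2\|\le\kappa z$ and $\|A\|\le C\sqrt z$.

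In $A^3$ the walks with $y_2=y_0$ or $y_3=y_1$ give $AD+DA-A$. If all four vertices are distinct, we can take $J_{\rm in}=Q_{y_3y_2}Q_{y_2y_1}$, a product of commuting projections. Summing over $y_1$, then $y_2$, then $y_3$ gives at most $\kappa^2z$. The remaining walks have $y_3=y_0$. For them we take $J_{\rm in}=Q_{y_2y_1}$, whose sum is at most $\kappa z$.
\end{proof}

\subsection{Reduction to flips}

A \emph{path} is a nearest-neighbor walk without immediate reversals. For a path $p=(x,y,w)$ let $R_p=P_{yw}P_{xy}$, and let $Y_x$ be the sum of $R_p$ over the two-step paths that start at $x$. We work with families of vectors $\varphi=(\varphi_x)_{x\in\Lambda}$, with inner product $|\Lambda|^{-1}\sum_x\la\varphi_x,\varphi'_x\ra$. The self-adjoint operator
\[
(R\varphi)_x=\sum_{p=(x,y,w)}R_p\varphi_w
\]
describes the hopping of an unpaired spin across a dimer. Regard $\Psi$ as a constant family, let $\Pi\Psi=(\Pi_x\Psi)_x$, and set
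\[
\psi=\Psi-\Pi\Psi,\qquad\xi=R\Psi,\qquad\zeta=R\Pi\Psi,\qquad\mu=\|\psi\|^2,\qquad\rho=\|\xi\| .
\]
By translation invariance, each of these families has the same norm as any of its members. One can think of $\mu$ as the density of unpaired spins.

\begin{proposition}\label{prop energy}
For $d$ large enough and all $L$,
\[
2e_L-1+c(\mu+\rho^2)\le\la\cF_0\ra+\frac Cn .
\]
In particular $2e_L-1$, $\mu$, and $\rho^2$ are at most $C\sqrt z/n$.
\end{proposition}

We prepare the proof with two lemmas. Let
\[
\Delta_x=\frac1n\sum_{y\sim x}\Pi_y,\qquad|\varphi|_\Delta^2=\frac1{|\Lambda|}\sum_x\la\varphi_x,\Delta_x\varphi_x\ra .
\]
Since $|\la\varphi'_x,R_p\varphi_w\ra|\le\frac1n\|P_{yw}\varphi'_x\|\,\|P_{xy}\varphi_w\|$, the Schwarz inequality gives
\begin{equation}\label{Rbound}
|\la\varphi',R\varphi\ra|\le|\varphi'|_\Delta\,|\varphi|_\Delta,\qquad\|R\|\le\kappa u .
\end{equation}
Also, for a fixed edge $xy$, \eqref{TL} and \eqref{star} give
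\begin{equation}\label{row}
\Bigl\|\sum_{w\sim y,\,w\ne x}P_{yw}P_{xy}\varphi_w\Bigr\|^2\le\frac\kappa{n^2}\sum_w\|P_{xy}\varphi_w\|^2 .
\end{equation}

\begin{lemma}\label{lem paths}
(a) $\la\Pi\Psi,\zeta\ra\le\rho^2+\la\cF_0\ra+C/n$.

(b) $\|\zeta\|\le|\xi|_\Delta+Cn^{-1/2}$.
\end{lemma}

\begin{proof}
(a) The left side is $|\Lambda|^{-1}\sum\la P_{tx}P_{yw}P_{xy}P_{wv}\ra$. The sum is over paths $(x,y,w)$ and neighbors $t\sim x$, $v\sim w$.

If $t=y$, the term equals $n^{-2}\la P_{xy}P_{wv}\ra$. Summing first over $x$ and $v$, we see that these terms contribute at most $\kappa^2z/n^2$. The same holds for $v=y$. The terms with $t=v\ne y$ give $\la\cF_0\ra$. If $t,y,v$ are distinct, we commute projections on disjoint edges and write the term as $\la R_{(y,w,v)}\Psi,R_{(y,x,t)}\Psi\ra$. By positivity these terms contribute at most $\rho^2$.

(b) We have $\zeta_x=\sum P_{yw}P_{xy}P_{wv}\Psi$. The terms with $v=y$ sum to a vector of norm at most $\kappa z/n^2$. The terms with $v\ne y$ and $v\sim x$ sum to $\cF_x\Psi$, whose norm is at most $Cn^{-1/2}$ by Lemma \ref{lem flips}. The rest is $\zeta_x^\circ=\sum_pS_p\Psi$, where $p=(x,y,w,v)$ runs over geodesics of length three and $S_p=P_{yw}P_{xy}P_{wv}$. We expand $\|\zeta_x^\circ\|^2$ as a sum over pairs $p,p'$, and use positivity freely.

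The operator $\Pi_w-P_{wy}$ commutes with $P_{xy}$. By \eqref{row}, the pairs with $y=y'$ contribute at most
\[
\sum_y\Bigl\|\sum_wP_{yw}P_{xy}(\Pi_w-P_{wy})\Psi\Bigr\|^2\le\frac{\kappa^4z}{n^2}.
\]
At most two sites $y$ join $x$ to a given $w$. So the pairs with $w=w'$ contribute at most
\[
2\sum_{y,w}\|P_{yw}P_{xy}(\Pi_w-P_{wy})\Psi\|^2\le\frac{2\kappa^3z}{n^2}.
\]
At most six geodesics join $x$ to a given $v$. So the pairs with $v=v'$ contribute at most
\[
6\sum_p\|S_p\Psi\|^2=\frac6{n^2}\sum_p\la P_{xy}P_{wv}\ra\le\frac{6\kappa^2z}{n^2}.
\]

In the remaining pairs, $(v',w',y',x,y,w,v)$ is self-avoiding. Let $P_1,\dots,P_6$ be the projections on its successive edges. Then
\[
S_{p'}^*S_p=(P_1P_3P_5)(P_2P_4P_6),\qquad R_{(y',w',v')}^*R_{(y',x,y)}R_{(y,w,v)}=(P_2P_4P_6)(P_1P_3P_5).
\]
These operators are adjoint to each other, so their expectations agree. After averaging over $x$, the remaining pairs therefore contribute at most $\la\xi,R\xi\ra\le|\xi|_\Delta^2$.
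\end{proof}

Fix $\eps_1>0$ so small that $q=(1+\eps_1)\sqrt{2/(8+\eps)}$ is less than $\frac12$.

\begin{lemma}\label{lem Delta}
If $2e_L\le1+\eps_1$, then $|\psi|_\Delta\le q\sqrt\mu+Cn^{-1/2}$ and $|\xi|_\Delta\le q\rho+Cn^{-1/2}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem weights} with $r=1+\eps_1$ on the neighbors of $x$ and $r=1$ elsewhere. This gives
\[
\Delta_x\le ue_L(2+\eps_1)+\frac{H-E}{\eps_1n}\le q^2+\frac{H-E}{\eps_1n}.
\]
It remains to show that $\la\varphi,(H-E)\varphi\ra\le C$ for $\varphi=\psi_x$ and for $\varphi=\xi_x$.

Let $B_y=\sum_{w\sim y,\,w\ne x}P_{yw}P_{xy}$. By \eqref{row}, $\|B_y\|^2\le\kappa z/n^2$ and
\begin{equation}\label{Bsum}
\Bigl\|\sum_{y\sim x}B_y\varphi_y\Bigr\|^2\le\kappa u^2\sum_{y\sim x}\|P_{xy}\varphi_y\|^2 .
\end{equation}
In particular $\|Y_x\|\le\kappa u$. Since $[H,\Pi_x]=Y_x^*-Y_x$, the bound for $\psi_x$ follows.

For $\xi_x=Y_x\Psi$, write $[H,R_p]=R_pH_p-H_pR_p$, where $H_p$ is the sum of $P_f$ over the edges that meet $p$. By positivity,
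\[
\la\xi_x,(H-E)\xi_x\ra\le\sum_p\la\xi_x,R_p(\Pi_x+\Pi_y+\Pi_w)\Psi\ra
=\Bigl\la\xi_x,\;Y_x\Pi_x\Psi+\sum_yB_y\Pi_y\Psi+\zeta_x\Bigr\ra .
\]
All vectors on the right have bounded norm. For the middle one this follows from \eqref{Bsum} and the identity $P_{xy}\Pi_y=P_{xy}+B_y^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop energy}]
Assume first that $2e_L\le1+\eps_1$. Expanding $\Pi_y^2$ and averaging over $y$ gives $\la\Pi_0^2\ra=\la\Pi_0\ra+\la\Psi,R\Psi\ra$. Therefore
\[
2e_L-1=-\mu+\la\Psi,R\Psi\ra=-\mu+\la\psi,\xi\ra+\la\psi,\zeta\ra+\la\Pi\Psi,\zeta\ra .
\]
We also have $\rho^2=\la\xi,R\psi\ra+\la\xi,\zeta\ra$. Apply \eqref{Rbound} and Lemmas \ref{lem paths} and \ref{lem Delta} to these two identities. With the error term $\mathcal E=C(\sqrt\mu+\rho)n^{-1/2}+C/n$, we get
\begin{align*}
2e_L-1-\la\cF_0\ra&\le-\mu+(1+q)\sqrt\mu\,\rho+\rho^2+\mathcal E,\\
0&\le q^2\sqrt\mu\,\rho-(1-q)\rho^2+\mathcal E .
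\end{align*}
Add ten times the second line to the first. Since $1+q+10q^2\le4$,
\[
2e_L-1-\la\cF_0\ra\le-(\sqrt\mu-2\rho)^2-(5-10q)\rho^2+11\mathcal E .
\]
The quadratic form on the right is negative definite because $q<\frac12$. It absorbs the linear part of $\mathcal E$ at a cost $C/n$, and the inequality follows. The last assertion of the proposition follows from Lemma \ref{lem flips} and $2e_L\ge1$.

We remove the assumption by downward induction on $n$, at fixed $d$ and $L$. It holds for large $n$, since $2e_L\le\kappa$. The matrix $nH$ for $n$ is a compression of the matrix $(n+1)H$ for $n+1$, so $e_L(n)\le(1+\frac1n)e_L(n+1)$. If the assumption holds for $n+1$, we obtain $2e_L(n)\le(1+\frac1n)(1+C\sqrt z/n)$. This is at most $1+\eps_1$ when $d$ is large.
\end{proof}

\section{An infrared bound for dimers}\label{sec IR}

We still assume $n\ge(8+\eps)d$. Let $\omega$ be a weak limit point of $\la\cdot\ra$ as $L\to\infty$. It is a ground state, invariant under $SU(n)$ and under all lattice symmetries. The \emph{layer} of an edge is the set of its translates in the directions perpendicular to it. For $f=\{0,\ee_1\}$, define the measure $\nu$ on $(-\pi,\pi]^{d-1}$ by
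\[
\omega(P_fP_{f+y})=\int\ex^{\mathrm ik\cdot y}\,\nu(dk),\qquad y\perp\ee_1 .
\]
Its total mass is $\omega(P_f)\le\kappa/z$. Let $\gamma(k)=\frac1{d-1}\sum_{j=2}^d\cos k_j$.

\begin{proposition}\label{prop IR}
For $d$ large enough, $\int_{k\ne0}\gamma(k)^2\,\nu(dk)\le Cz^{-11/10}$.
\end{proposition}

We work on the torus and identify the layer of $\{0,\ee_1\}$ with $\T=(\Z/L\Z)^{d-1}$. Its edges are written $f=\{x,x'\}$ with $x'=x+\ee_1$.

\subsection{Probes}

A \emph{probe} is an auxiliary system with space
\[
\mathbb C|{\rm in}\ra\oplus(\mathbb C^n\otimes\mathbb C^n)\oplus\mathbb C|{\rm out}\ra .
\]
The middle summand carries two spins $\alpha,\alpha'$. We denote its projection by $1_{\rm on}$, and we say that the probe is \emph{on} there. The initial and final vectors are $|{\rm in}\ra$ and $|{\rm out}\ra$. Let
\[
\tau=\frac n{z^4},\qquad g=\sqrt2\,z^4,
\]
\[
B^{ab}=E_\alpha^{ab}\bigl(1_{\rm on}+g|s\ra\la{\rm in}|\bigr),\qquad\tilde B^{ab}=\bigl(1_{\rm on}+g|{\rm out}\ra\la s|\bigr)E_{\alpha'}^{ab}.
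\]
To \emph{attach} a probe to $f$ means to add
\[
\frac1n\sum_{a,b}\bigl(E_x^{ab}B^{ab}+E_{x'}^{ab}\tilde B^{ab}\bigr)-1_{\rm on}
\]
to the generator $-H$ during the time interval $[0,\tau]$.

Let $G(f,f')$ be the partition function with one probe attached to $f$ and another to $f'$, divided by $\Tr\ex^{-\beta H}$, in the limit $\beta\to\infty$. For neighbors $f,f'\in\T$, define $G^\sharp$ in the same way, with the two probes also coupled to each other during $[0,\tau]$ by
\[
\frac1n\sum_{a,b}\bigl(B^{ab}\otimes B^{ab}+\tilde B^{ab}\otimes\tilde B^{ab}\bigr).
\]
These limits are matrix elements of $\ex^{\tau\cG}$ between $\Psi\otimes|{\rm in},{\rm in}\ra$ and $\Psi\otimes|{\rm out},{\rm out}\ra$, where $\cG$ is $E-H$ plus the probe terms.

\begin{lemma}\label{lem probes}
We have $|G(f,f')|\le C$ and $|G^\sharp|\le Cz^{16}$. If $f\ne f'$, then
\[
|G(f,f')-\la P_fP_{f'}\ra|\le Cz^{-3}.
\]
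\end{lemma}

\begin{proof}
The generator $\cG$ is block triangular with respect to the three states of each probe. When the set of probes that are on is $I\subset\{1,2\}$, the diagonal block is
\[
\cG_I=E-H+\sum_{j\in I}\bigl(P_{x_j\alpha_j}+P_{x'_j\alpha'_j}-1\bigr).
\]
In the case of $G^\sharp$, the block with $|I|=2$ also contains $P_{\alpha_1\alpha_2}+P_{\alpha'_1\alpha'_2}$.

\emph{Step 1: $\cG_I\le Cu$.} For a graph $\mathsf G$ with degrees at most $z+2$, let $\lambda(\mathsf G)=\|\sum_bP_b\|$, where $b$ runs over its edges. Let $\mathsf G-b$ be the graph without the edge $b$, and let $\mathsf G\ominus b$ be the graph without the endpoints of $b$. The projection $P_b$ commutes with $\sum_{b'}P_{b'}$ up to an error of norm $Cu$. Decomposing according to $P_b$, we get the upper bound in
\begin{equation}\label{delete}
1+\lambda(\mathsf G\ominus b)\le\lambda(\mathsf G)\le\max\bigl\{\lambda(\mathsf G-b),\,1+\lambda(\mathsf G\ominus b)\bigr\}+Cu .
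\end{equation}
The lower bound is the variational principle. Apply the upper bound to each of the new edges, of which there are at most six. This gives
\[
\cG_I\le E-|I|+\max_M\bigl(|M|+\lambda(\Lambda\ominus M)\bigr)+Cu,
\]
where $M$ runs over matchings that consist of new edges.

Divide the new edges into $|I|$ groups. If both probes are on, and they are attached to the same edge or coupled to each other, the groups are the primed and the unprimed edges. Otherwise there is one group for each probe. In every case $M$ contains at most two edges from each group. If it contains two, they cover the endpoints of an edge of $\Lambda$. The lower bound in \eqref{delete} now shows that $|M|+\lambda(\Lambda\ominus M)\le-E+|I|$, as required. Since $u\tau=z^{-3}$, we have $\|\ex^{t\cG_I}\|\le C$ for $0\le t\le\tau$.

\emph{Step 2: upper bounds.} The off-diagonal blocks of a single probe are $\frac gnW$ and $\frac gn\tilde W^*$, where
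\[
W=nP_{x\alpha}|s\ra_{\alpha\alpha'},\qquad\tilde W=nP_{x'\alpha'}|s\ra_{\alpha\alpha'}
\]
are isometries and $\frac gn=\sqrt2/\tau$. The mutual coupling adds off-diagonal blocks of norm at most $Cg^2/n\le Cz^4/\tau$. The Dyson series in the off-diagonal blocks terminates at fourth order. This gives $|G|\le C$ and $|G^\sharp|\le Cz^{16}$.

\emph{Step 3: comparison.} Let $f\ne f'$. Since $(g\tau/n)^2/2=1$, the Dyson series expresses $G(f,f')$ as an average over the times at which each probe is switched on and off. The quantity being averaged is a product of propagators $\ex^{t\cG_I}$, with one factor $W$ and a later factor $\tilde W^*$ for each probe.

Consider the first probe. From \eqref{TL} we have
\[
\tilde W^*=\tilde W^*P_{x'\alpha'},\qquad P_{x'\alpha'}W=WP_f,\qquad\tilde W^*WP_f=P_f .
\]
The operator $WP_f$ removes a singlet from $xx'$ and creates singlets on $x\alpha$ and $x'\alpha'$. For $1\notin I$,
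\[
\bigl\|[\cG_{I\cup\{1\}},P_{x'\alpha'}]\bigr\|\le Cu,\qquad\bigl\|\cG_{I\cup\{1\}}WP_f-WP_f\,\cG_I\bigr\|\le Cu .
\]
To see the second bound, note that $(P_{x\alpha}+P_{x'\alpha'}-1)WP_f=WP_f$ cancels the term $WP_fP_f$. Every other term that meets $f$ has norm $\frac1n$, and the terms that do not meet $f$ commute with $WP_f$.

We can thus move $P_{x'\alpha'}$ back from $\tilde W^*$ to $W$, and then move $WP_f$ forward to $\tilde W^*$. Both operators commute with the switching operators of the second probe. By Duhamel's formula and Step 1, the error is at most $Cu\tau$. The first probe is now replaced by an insertion of $P_f$. We treat the second probe in the same way. Finally, $\|[H,P_f]\|\le Cu$ allows us to move both projections to the same time.
\end{proof}

\subsection{Gaussian domination}

The function $G$ is symmetric and translation invariant on $\T$. Let $\hat G(k)=\sum_f\ex^{-\mathrm ik\cdot f}G(0,f)$.

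\begin{lemma}\label{lem Gauss}
For $k\ne0$ we have $\hat G(k)\le Cz^{16}/(1-\gamma(k))$.
\end{lemma}

\begin{proof}
Consider a reflection in one of the directions $2,\dots,d$. It divides $\T$ into halves $\T_\pm$. For $f\in\T_-$, let $v_f$ be the vector \eqref{gram} of the half-system with a probe attached to $f$.

For $f=\{x,x'\}$ on the boundary of $\T_-$, let $\tilde v_f$ be the vector of a second half-system. It contains a probe and the term $-1_{\rm on}$, but the probe is not coupled to the spins of $\Lambda_-$. Instead, $B^{ab}$ and $\tilde B^{ab}$ are added to the boundary operators $E_x^{ab}$ and $E_{x'}^{ab}$ during $[0,\tau]$. After gluing, this probe is attached to $\bar f$.

Divide the inner products by $\Tr\ex^{-\beta H}$ and let $\beta\to\infty$. The limits are
\[
\la v_f,v_{f'}\ra\to G(f,\bar f'),\qquad\la\tilde v_f,v_{f'}\ra\to G(f,f'),\qquad\la\tilde v_f,\tilde v_{f'}\ra\to
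\begin{cases}G(f,\bar f')&\text{if } f\ne f',\\ G^\sharp&\text{if } f=f'.\end{cases}
\]
For real functions on $\T_-$, define the symmetric forms
\[
G_0(b,b')=\sum b(f)b'(f')G(f,f'),\qquad G_1(b,b')=\sum b(f)b'(f')G(f,\bar f').
\]
Let $\Gamma=Cz^{16}$ be an upper bound for $|G^\sharp-G(f,\bar f)|$, and let $b_0$ be supported on the boundary. The vector $\sum_f(b+b_0)(f)v_f-\sum_fb_0(f)\tilde v_f$ has nonnegative squared norm, so
\begin{equation}\label{square}
G_1(b+b_0,b+b_0)-2G_0(b+b_0,b_0)+G_1(b_0,b_0)+\Gamma\|b_0\|^2\ge0 .
\end{equation}

For a real antisymmetric function $h$ on oriented edges of $\T$, let
\[
\Phi(h)=\la\dv h,G\dv h\ra-\Gamma\|h\|^2,
\]
where each edge is counted once in the norm. Let $h^\pm$ be the reflection symmetric function that agrees with $h$ inside $\T_\pm$ and vanishes on the edges that cross the planes. Let $b_\pm$ be the restriction of $\dv h^\pm$ to $\T_-$, and let $b_0(f)=h(f,\bar f)$ on the boundary. Then $\dv h$ equals $b_-+b_0$ on $\T_-$, and it equals the reflection of $b_+-b_0$ on $\T_+$. Hence
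\begin{align*}
\la\dv h,G\dv h\ra&=G_0(b_-+b_0,b_-+b_0)+G_0(b_+-b_0,b_+-b_0)+2G_1(b_-+b_0,b_+-b_0),\\
\la\dv h^\pm,G\dv h^\pm\ra&=2G_0(b_\pm,b_\pm)+2G_1(b_\pm,b_\pm).
\end{align*}
It follows that $\frac12(\Phi(h^-)+\Phi(h^+))-\Phi(h)$ equals the left side of \eqref{square} with $b=b_--b_+$. So it is nonnegative.

Now maximize $\Phi$ over the functions with values in a finite symmetric set that contains $0$, and choose a maximizer with the smallest support. As in Lemma \ref{lem weights}, a reflection across an edge in the support would produce a maximizer with smaller support. Therefore $\Phi\le\Phi(0)=0$. Taking $h$ to be the gradient of $\cos(k\cdot f)$ gives $z'(1-\gamma(k))\hat G(k)\le\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop IR}]
Let $w$ be the law of the simple random walk on $\T$ after $40$ steps. By Lemma \ref{lem Gauss},
\[
\sum_fw(f)G(0,f)\le\frac1{|\T|}\sum_fG(0,f)+\frac{Cz^{16}}{|\T|}\sum_{k\ne0}\frac{\gamma(k)^{40}}{1-\gamma(k)} .
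\]
With respect to the normalized Lebesgue measure we have $\int\gamma^{80}\le Cz^{-40}$. Also $\int(1-\gamma)^{-2}\le C$, since this integral is finite for $d=6$ and decreases with $d$ by convexity. So the last term is at most $Cz^{-4}$ as $L\to\infty$.

By Lemma \ref{lem probes} we may replace $G(0,f)$ by the correlation of the two projections, with an error $Cz^{-3}$. The term $f=0$ is harmless because $w(0)\le Cz^{-20}$ for large $L$. By convexity, the second moment of the average of $P_f$ over $\T$ is at most that of its average over a fixed box. Letting first $L$ and then the box grow, we see that this second moment is asymptotically at most $\nu(\{0\})$. We conclude that $\int_{k\ne0}\gamma^{40}\,d\nu\le Cz^{-3}$. H\"older's inequality then gives
\[
\int_{k\ne0}\gamma^2\,d\nu\le(\kappa/z)^{19/20}(Cz^{-3})^{1/20}\le Cz^{-11/10}.\qedhere
\]
\end{proof}

\section{Columnar order}\label{sec columns}

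We work in the GNS representation of $\omega$, with cyclic vector $\Omega$. The quantities $\mu$ and $\rho$ are local, and we keep the same names for their limits.

Consider the averages of $P_{f'}$ over growing boxes in the layer of $f$. Applied to $\Omega$ they converge by the mean ergodic theorem, and they asymptotically commute with local operators. So they converge strongly to a central element $\sa_f$, with $0\le\sa_f\le1$. We treat the $\sa_f$ as classical random variables. They all have the same law. Invariance under translations along the layer gives, for bounded Borel functions $F$,
\begin{equation}\label{self}
\omega\bigl(P_fF(\sa_f)\bigr)=\omega\bigl(\sa_fF(\sa_f)\bigr).
\end{equation}
Write $\sa_y$ for the variable of the edge $\{0,y\}$. Proposition \ref{prop IR} says that
\begin{equation}\label{conc}
\sum_{y\sim0}\bigl\|(\ell_y/z'-\sa_y)\Omega\bigr\|^2=z\int_{k\ne0}\gamma^2\,d\nu=o(1).
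\end{equation}

For $\sigma\in(0,\frac1{100}]$, let
\[
I_\sigma=\bigl\{a\in[0,1]:2a\sqrt{1-a}>c_*-\sigma\bigr\}.
\]
This is an interval in $(\frac12,1)$ that shrinks to $\frac23$ as $\sigma\to0$.

\begin{proposition}\label{prop hubs}
For each $\sigma$, and for $d$ large enough,
\[
\frac n{\sqrt{z'}}\,\omega(\cF_0)\le c_*-\tfrac34\sigma+\sigma z\,\omega\bigl(1_{I_\sigma}(\sa_f)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\varphi=(P_{0y}\Omega)_y$, $\hat A=A/\sqrt{z'}$, and $\hat D=D/z'$. The left side equals $\la\varphi,\hat A\varphi\ra$. We have $\|\varphi\|^2\le\kappa$ and $\|\hat A\|\le C_0$ for a constant $C_0$. Let $\sa$ be the diagonal operator with entries $\sa_y$. By \eqref{conc}, $\|(\hat D-\sa)\varphi\|=o(1)$.

Let $\delta\in(0,\frac12)$, to be chosen below. Call $y$ \emph{large} if $\sa_y>\delta$, and \emph{small} otherwise. Since $\sum_y\omega(\sa_y)\le\kappa$, the event that there are more than $z^{1/4}$ large indices has probability $o(1)$. Its indicator is central, so it contributes $o(1)$ to $\la\varphi,\hat A\varphi\ra$. On its complement we split $\varphi$ into the parts $\varphi^{\rm l}$ and $\varphi^{\rm s}$ with large and small indices.

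\emph{Small indices.} By Lemma \ref{lem flips}, $\hat A^3=\hat A\hat D+\hat D\hat A+O(z^{-1/2})$. For odd $j$, multiply this by $(-1)^i\hat A^i$ on the left and by $\hat A^{j-1-i}$ on the right, and sum over $0\le i<j$. The sum telescopes, and we get
\[
\hat A^{j+2}=\hat A^j\hat D+\hat D\hat A^j+o(1).
\]
By Weierstrass' theorem there is an odd polynomial $F$ with $|t^2F(t)-t|\le\sigma/20$ on $[-C_0,C_0]$. Since $\|\hat D\varphi^{\rm s}\|\le\delta\sqrt\kappa+o(1)$, we obtain
\[
\la\varphi^{\rm s},\hat A\varphi^{\rm s}\ra\le\frac{\kappa\sigma}{20}+2\kappa\delta\max_{|t|\le C_0}|F(t)|+o(1).
\]
We choose $\delta$, depending on $\sigma$, so that the right side is at most $\sigma/8+o(1)$.

\emph{Large indices.} By Lemma \ref{lem flips}, the compressions of $A$ and $N_2$ to the large indices have norm at most $\kappa z^{1/4}$. Hence $\la\varphi^{\rm l},\hat A\varphi^{\rm l}\ra=o(1)$. For any central $\theta$ with $\frac12\le\theta\le3$, we also get
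\begin{align*}
2\operatorname{Re}\la\varphi^{\rm s},\hat A\varphi^{\rm l}\ra
&\le\la\varphi^{\rm s},\theta\varphi^{\rm s}\ra+\la\varphi^{\rm l},\theta^{-1}\hat A^2\varphi^{\rm l}\ra\\
&\le\la\varphi^{\rm s},\theta\varphi^{\rm s}\ra+\la\varphi^{\rm l},\theta^{-1}\sa\,\varphi^{\rm l}\ra+o(1).
\end{align*}
Altogether,
\begin{equation}\label{theta}
\la\varphi,\hat A\varphi\ra\le\sum_y\omega\Bigl(P_{0y}\Bigl[\theta\,1_{\sa_y\le\delta}+\frac{\sa_y}\theta1_{\sa_y>\delta}\Bigr]\Bigr)+\frac\sigma8+o(1).
\end{equation}

\emph{Choice of $\theta$.} Let $\theta_0=c_*-\sigma$, so that $\theta_0^2>\frac12$. For $a>\theta_0^2$ put
\[
\vartheta(a)=\min\bigl\{a/\sqrt{1-a},\,3\bigr\}\ge\theta_0 .
\]
Let $\chi_y$ be the indicator of $\sa_y>\theta_0^2$, and let $\vartheta_y=\vartheta(\sa_y)$. Let $\theta$ be the largest of $\theta_0$ and those $\vartheta_y$ for which $\chi_y=1$.

The bracket in \eqref{theta} is then at most $\theta+\chi_y(\sa_y/\vartheta_y-\vartheta_y)$. Also
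\[
\omega(\theta\Pi_0)\le\omega(\theta)+3\sqrt\mu,\qquad\theta\le\theta_0+\sum_y\chi_y(\vartheta_y-\theta_0),
\]
and $\mu=o(1)$ by Proposition \ref{prop energy}. Using \eqref{self}, we find
\[
\la\varphi,\hat A\varphi\ra\le\theta_0+\sum_y\omega\Bigl(\chi_y\Bigl[(1-\sa_y)\vartheta_y+\frac{\sa_y^2}{\vartheta_y}-\theta_0\Bigr]\Bigr)+\frac\sigma8+o(1).
\]
If $\vartheta_y<3$, the last bracket equals $2\sa_y\sqrt{1-\sa_y}-\theta_0$, which is at most $\sigma1_{I_\sigma}(\sa_y)$. If $\vartheta_y=3$, then $\sa_y>0.9$ and the bracket is negative. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm dimers}]
Choose $\sigma\le\eps/10$ such that $I_\sigma\subset[\frac23-\frac\eps2,\frac23+\frac\eps2]$. Lemma \ref{lem trial}(a) and Propositions \ref{prop energy} and \ref{prop hubs} give
\begin{equation}\label{sandwich}
c_*\le\frac{n(2e_\infty-1)}{\sqrt{z'}}\le c_*-\tfrac34\sigma+\sigma z\,\omega\bigl(1_{I_\sigma}(\sa_f)\bigr)+o(1).
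\end{equation}
Since $z\,\omega(1_{I_\sigma}(\sa_f))\le2z\,\omega(\sa_f)\le2\kappa\le3$, this proves the statement about the energy. For large $d$ it also shows that $\sa_f\in I_\sigma$ with positive probability.

Let $\sa^{(m)}$ be the variable of the layer that contains $\{m\ee_1,(m+1)\ee_1\}$. Let $F$ be a continuous function that is positive on $I_\sigma$ and vanishes elsewhere, and put
\[
F_N=\prod_{m=0}^{N-1}F\bigl(\sa^{(2m)}\bigr).
\]
This is a strong limit of real local operators in the half-space $x_1\le2N-1$. Its product with its reflection in the plane $x_1=2N-\frac12$ is $F_{2N}$. So \eqref{RP} gives $\omega(F_{2N})\ge\omega(F_N)^2$. Since $\omega(F_1)>0$, we have $\omega(F_N)>0$ whenever $N$ is a power of $2$.

For such $N$, let $\omega_N=\omega(F_N\,\cdot\,)/\omega(F_N)$. This state is dominated by a multiple of $\omega$. The ground states form a weakly closed face of the state space \cite[Theorem 5.3.37]{BraR}, so $\omega_N$ is a ground state. It is invariant under $SU(n)$ and under translations by $\ee_2,\dots,\ee_d$. If $f$ lies in one of the $N$ layers that appear in $F_N$, then $\omega_N(P_f)=\omega_N(\sa_f)\in I_\sigma$.

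Average the translates of $\omega_N$ by $-2m\ee_1$, $0\le m<N$, and let $\omega_1^+$ be a limit point as $N\to\infty$. This is a ground state with the required invariances, and $|\omega_1^+(P_f)-\frac23|\le\frac\eps2$ for all $f\in\mathcal C_1^+$. Every other edge $f'$ shares a site with some $f\in\mathcal C_1^+$, and $P_f+P_{f'}\le1+\frac2n$ by \eqref{star}. Hence $\omega_1^+(P_{f'})\le\frac13+\eps$ for large $d$. The other states are the images of $\omega_1^+$ under lattice symmetries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Neel}(b)]
Choose $\omega$ along a sequence that realizes the $\limsup$. As before, the averages of $E_x^{ab}$ over even sites converge to central elements. They are the entries $\varrho_{ba}$ of a random density matrix $\varrho$.

Since $K$ is positive definite, its average over $\Lambda$ is at most its average over the even sites. Now use \eqref{perm}, the identity $T_{xy}=\sum_{a,b}E_x^{ab}E_y^{ba}$, and the comparison with box averages from the proof of Proposition \ref{prop IR}. This gives
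\[
\limsup_L\mm_L\le2\,\omega(\Tr\varrho^2)=2\,\omega(\varrho_0),
\]
where $\varrho_x$ is the matrix $\varrho$ acting on the spin at $x$.

We have $\omega(\varrho_0)\le\omega(\Pi_0\varrho_0\Pi_0)+(1+\kappa)\sqrt\mu$. The diagonal terms of $\Pi_0\varrho_0\Pi_0$ contribute $\omega(\Pi_0)/n$. For $y\ne w$ we have $P_{xy}\varrho_xP_{xw}=P_{xy}P_{xw}\varrho_y^{\mathsf T}$. By invariance under even translations, the off-diagonal terms therefore contribute $\omega(Y_y^*\varrho_y^{\mathsf T})\le\rho$, where $y$ is an odd site. Proposition \ref{prop energy} now gives $\omega(\varrho_0)\le C(\sqrt z/n)^{1/2}$.
\end{proof}

\section{N\'eel order}\label{sec Neel}

Now let $n\le(8-\eps)d$, so that $u>\frac14$. The nearest-neighbor correlation is too small to contradict the infrared bound for spins. Instead we show that the neighbors of a site contain a condensate, and we use it to bound the correlation at distance four.

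Let $N$ be a set of sites in one sublattice. Decompose their tensor product according to Young diagrams $\lambda$ with at most $n$ rows, and view the length $\lambda_1$ of the first row as an operator. We use four standard facts.

Let $x\notin N$. By Pieri's rule and the formula for the Casimir operator, the eigenvalues of $n\sum_{y\in N}P_{xy}$ are among the numbers $n+\lambda_i-i$. Those of $\sum_{y\in N}T_{xy}$ are among the numbers $\lambda_i-i+1$. Hence
\begin{equation}\label{Young1}
\sum_{y\in N}P_{xy}\le1+\frac{\lambda_1}n,\qquad\sum_{y\in N}T_{xy}\le\lambda_1 .
\end{equation}
By the theory of Jucys--Murphy elements \cite{OV}, the sum of all transpositions of $N$ equals the sum of the contents of the boxes of $\lambda$. The sum of all $3$-cycles equals the sum of the squared contents minus $\binom{|N|}2$. Hence
\begin{equation}\label{Young2}
\sum_{\substack{y,y'\in N\\ y\ne y'}}T_{yy'}\ge\lambda_1^2-2n|N|,\qquad\sum_{3\text{-cycles }\pi'}\pi'\ge\tfrac13(\lambda_1-1)^3-\tfrac12|N|^2,
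\end{equation}
where the first sum is over ordered pairs.

\begin{lemma}\label{lem four}
For $d$ large enough, $nK(\ee_1+\ee_2+\ee_3+\ee_4)\ge c$.
\end{lemma}

\begin{proof}
Let $N$ be the set of neighbors of $0$, and let $t$ be the average of $\la T_{yy'}\ra$ over distinct $y,y'\in N$. By \eqref{Young1}, $\la\lambda_1\ra\ge n(2e_L-1)$.

Suppose first that $u\ge100$. Lemma \ref{lem trial}(b) with $m=1$ gives $\la\lambda_1\ra\ge z-n\ge0.99z$. Then $t\ge0.96$ by \eqref{Young2}.

Suppose next that $u\le100$, so that $n$ is of order $d$. Since $\sqrt u\ge\frac12+c$, Lemma \ref{lem trial}(b) with a small fixed $m$ gives $2e_L\ge1+c$. Thus $\la\lambda_1\ra\ge cz$. By \eqref{Young2} and Jensen's inequality, the average $t'$ of $\la\pi'\ra$ over the $3$-cycles of $N$ is at least $c$. We now compare $t'$ with $t$.

Let $p_j$ be the probability that $j$ uniformly chosen distinct sites of $N$ lie on one loop. By \eqref{perm},
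\[
p_2\le\frac tn,\qquad p_j\le\frac{(j-1)!}{n^{j-1}},\qquad t'\le n^2p_3+3p_2+\frac1{n^2}.
\]
The second bound holds because each $j$-cycle has expectation at most $1$. Let $\cN$ be the number of other sites of $N$ on the loop of a uniformly chosen site of $N$. Then
\[
\E\,\cN\le ut,\qquad\E\,\cN(\cN-1)^2\le2u^2+6u^3 .
\]
The Schwarz inequality gives $(z-1)(z-2)p_3=\E\,\cN(\cN-1)\le C\sqrt t$. Therefore $t'\le C\sqrt t+4/n$, and $t\ge c$.

Let $t_j=\la T_{0,\ee_1+\dots+\ee_j}\ra$ for $j=2,4$. All but a fraction $O(1/d)$ of the pairs in $N$ are perpendicular, so $t_2\ge t-O(1/d)$. Now consider the larger set $N'=\{\pm\ee_i\pm\ee_j:i\ne j\}$, which has $2d(d-1)$ sites. For this set, \eqref{Young1} gives $\la\lambda_1\ra\ge|N'|t_2$. All but a fraction $O(1/d)$ of its pairs involve four distinct directions, and $n/|N'|=O(1/d)$. So \eqref{Young2} gives $t_4\ge t_2^2-O(1/d)$.

In the first case we get $t_4\ge0.9$, while $\frac1n\le\frac12$. In the second case $t_4\ge c$ and $\frac1n=o(1)$. In both cases $t_4-\frac1n\ge c$, and the lemma follows from \eqref{perm}.
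\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Neel}(a)]
We recall the infrared bound for spins \cite{DLS,KLS,Uel}, keeping track of its dependence on $n$. Let $X=E^{11}-E^{22}$, so that $\la X_0X_x\ra=\frac2nK(x)$. Let $\hat X_k=|\Lambda|^{-1/2}\sum_x\ex^{\mathrm ik\cdot x}X_x$, and now put $\gamma(k)=\frac1d\sum_{j=1}^d\cos k_j$.

The projection $P_{xy}$ is the sum of $\frac1{2n}X_xX_y$ and of terms $O_xO_y$ with $O$ real. Gaussian domination therefore gives, in the Gibbs state and for $k\neq0$,
\[
\int_0^\beta\bigl\la\ex^{tH}\hat X_k^*\ex^{-tH}\hat X_k\bigr\ra_\beta\,dt\le\frac{Cn}{z(1-\gamma(k))}.
\]
Since $(X_x-X_y)P_{xy}=0$, and by $SU(n)$ invariance, the double commutator satisfies
\[
\la[\hat X_k^*,[H,\hat X_k]]\ra\le Cz\la X_0^2P_{0\ee_1}\ra=\frac{2Cz}n\la P_{0\ee_1}\ra\le\frac{2C\kappa}n .
\]
By the Falk--Bruch inequality \cite{DLS}, in the limit $\beta\to\infty$, $\la\hat X_k^*\hat X_k\ra$ is at most half the geometric mean of these two bounds. As $\kappa/z\le5/n$, we obtain
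\[
\hat K(k)\le\frac{C\sqrt n}{\sqrt{1-\gamma(k)}},\qquad k\ne0 .
\]

Let $w$ be the law of the simple random walk on $\Lambda$ after four steps. With probability $1-O(1/d)$ the steps are in four distinct directions. Since $K\ge0$, Lemma \ref{lem four} gives
\[
c\le n\sum_xw(x)K(x)\le\mm_L+\frac{Cn^{3/2}}{|\Lambda|}\sum_{k\ne0}\frac{\gamma(k)^4}{\sqrt{1-\gamma(k)}} .
\]
As $L\to\infty$, the last term is at most $Cn^{3/2}d^{-2}\le Cd^{-1/2}$, by the Schwarz inequality. This proves the claim for large $d$.
\end{proof}

\section{Discussion}

In high dimensions, the ground state of \eqref{Ham} changes from N\'eel order to columnar dimerization at $n=(8+o(1))d$. The same constant comes out of two independent calculations. The trial state of Lemma \ref{lem trial}(b) improves on a dimer covering when $\sqrt u>\frac12$, and the quadratic form in the proof of Proposition \ref{prop energy} is negative definite when $\sqrt u<\frac12$. The constant $c_*$ is likewise obtained from both sides, in \eqref{sandwich}. Only the last step of the proof selects a particular state. Every limit of the torus ground states already has long-range order of the bond energy within layers.

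The dimension $d_0$ is not explicit, and our estimates say nothing about the cubic lattice. In the dimerized regime we prove that the N\'eel order parameter is small, but not that it vanishes. It does vanish for the very large $n$ covered by \cite{BR}, and we expect this for all $n\ge(8+\eps)d$. We also expect that the states $\omega_i^\pm$ are gapped, that they are the only pure periodic ground states, and that the columnar order survives at temperatures of order $\sqrt d/n$.

Finally, columnar order gains an energy of order $d^{-1/2}$ per site near $n=8d$, while the gain from N\'eel order starts from zero there. This suggests a first-order transition whose jump in magnetization vanishes as $d\to\infty$. A proof would require control of the window around $8d$ that our theorems leave open.

\end{document}
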